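\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ww}{\langle w\rangle}
\newcommand{\ws}{\langle w_*\rangle}
\newcommand{\QRL}{\mathcal Q_{\rm RL}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\tin}{\tau_{\rm in}}
\newcommand{\fin}{f_{\rm in}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\title[Global solutions of the relativistic Landau equation]{Global existence and thermalization for the relativistic Landau equation far from equilibrium}
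\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global smooth solutions of the spatially inhomogeneous relativistic Landau equation that describe a plasma expanding into vacuum. The data are given on a hyperboloid, may have finite mass and energy, and need not be close to a global or local equilibrium. They satisfy a lower bound on the density, and they are either small, or of any size and sufficiently cold.

However small the data, collisions never become negligible. Along every timelike ray, the solution converges to a Maxwellian whose temperature decays like the inverse square of proper time.
\end{abstract}

\maketitle

\section{Introduction}

This article studies the long-time behavior of the relativistic Landau equation, the kinetic model of Belyaev and Budker \cite{BB} for Coulomb collisions in a fast plasma. Setting the speed of light to $1$ and $p^0=\sqrt{1+|p|^2}$, the particle density $f(t,x,p)\geq0$ solves
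\begin{equation}\label{e.main}
\Big(\partial_t+\frac p{p^0}\cdot\nabla_x\Big)f=\QRL(f,f),\qquad
\QRL(f,g)=\nabla_p\cdot\int_{\R^3}\Phi(p,q)\big(f(q)\nabla g(p)-g(p)\nabla f(q)\big)\dd q .
\end{equation}
If the relative rapidity $r\geq 0$ is defined by $\cosh r=p^0q^0-p\cdot q$, the kernel is
\[
\Phi=\frac{\cosh^2r}{p^0q^0\sinh^3r}\,S,\qquad
S=\sinh^2r\,\Id-p\otimes p-q\otimes q+\cosh r\,(p\otimes q+q\otimes p).
\]

Global smooth solutions of \eqref{e.main} exist near the J\"uttner equilibria \cite{SG,YY}. Far from equilibrium, Henderson, Snelson, Tarfulea, and Taskovi\'c \cite{HSTT} proved that a rapidly decaying solution is smooth for as long as it is bounded, its energy density is bounded, and its mass density is bounded below. They left existence open. To our knowledge, no spatially inhomogeneous solution away from equilibrium has been shown to be smooth for all time, and neither has any nonzero solution of finite mass in the whole space.

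Here we construct such solutions. One might expect a plasma that disperses into vacuum to become collisionless, but this is false for Coulomb interactions. The density decays like $t^{-3}$ and the local spread of momenta decays like $t^{-1}$, so the collision frequency does not decay at all. Even for small data, the problem is not a perturbation of free transport.

\subsection{Main results}

We work inside the light cone, which is foliated by the hyperboloids $\Sigma_\tau=\{t=\sqrt{\tau^2+|x|^2}\}$. Let $\LL$ be the proper orthochronous Lorentz group and $o=(1,0,0,0)$. We regard $f$ as a function of $(\tau,y,w)\in[1,\infty)\times\LL\times\R^3$ through
\begin{equation}\label{e.coords}
(t,x)=\tau\,yo,\qquad (p^0,p)=y\,(w^0,w/\tau),\qquad w^0=\sqrt{1+|w|^2/\tau^2}.
\end{equation}
Thus $y$ is the rest frame of the ray from the origin through $(t,x)$, and $w/\tau$ is the momentum in that frame. Let $E_1,\dots,E_6$ be the left-invariant vector fields on $\LL$ generated by the three boosts and the three rotations, in this order. With Haar measure $\dd y$, the mass on $\Sigma_\tau$ is $\iint f\dd w\dd y$.

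The size of the data on each ray is measured by a smooth function $\rho:\LL\to(0,1]$ with $|E\log\rho|\leq C_0$. We assume that $\fin\geq0$ is smooth on $\Sigma_{\tin}\times\R^3$, and that for every word $I$ and multi-index $\sigma$,
\begin{equation}\label{e.upper}
|E^I\partial_w^\sigma\fin|\leq C_{I,\sigma}\,\rho(y)\,e^{-|w|^2/C_0},\qquad\text{with } C_{I,\sigma}\leq C_0\text{ when }|I|+|\sigma|\leq50 .
\end{equation}
Writing $f^\flat$ for the solution of the free transport equation with data $\fin$, we also assume
\begin{equation}\label{e.lower}
\int_{\R^3}f^\flat(\tau,y,w)\dd w\geq\frac{\rho(y)}{C_0}\qquad\text{for all }\tau\geq\tin,\ y\in\LL .
\end{equation}
For example, \eqref{e.lower} holds if $\fin\gtrsim\rho$ on a fixed ball around $w=0$.

Our first result is global existence.

\begin{theorem}\label{t:global}
For every $C_0\geq1$, there are $\eps,b_0,C>0$ with the following property. Let $\tin\geq1$, let $\rho$ and $\fin$ be as above, and assume
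\begin{equation}\label{e.small}
\sup\rho\leq\eps\,\tin .
\end{equation}
Then \eqref{e.main} has a smooth solution $f\geq0$ on $\{\tau\geq\tin\}\times\R^3$ with $f=\fin$ on $\Sigma_{\tin}$. It is unique among regular solutions (see Section \ref{s:local}), and for all $\tau$ and $y$,
\[
\int_{\R^3}f\dd w\geq\frac{\rho(y)}C,\qquad\int_{\R^3}f^2e^{b_0|w|^2}\dd w\leq C\rho(y)^2 .
\]
\end{theorem}

Condition \eqref{e.small} covers two regimes.
\begin{itemize}
\item \emph{Near vacuum.} Take $\tin=1$ and $\rho\leq\eps$. The data are small, with a relativistic spread of momenta.
\item \emph{Large, cold data.} If $\tin\geq1/\eps$, then \eqref{e.small} is automatic. Since $C_0$ is arbitrary, so are the amplitude, the mass, and the distance from local equilibrium. The rest-frame momenta are of size $1/\tin$, and the plasma undergoes about $\tin$ collision times while its size doubles.
\end{itemize}
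A simple example is $\fin=a(\tau/t)^k\Gamma(|w|^2)$, where $\Gamma\geq0$ is any smooth, compactly supported function with $\Gamma(0)>0$. The mass and energy are finite when $k>3$, and the theorem applies when $a\le 1$ and $a/\tin$ is small.

Our second result describes the solution for large times. By a Maxwellian we mean a function $c_1e^{-c_2|w-w_1|^2}$ with $c_1,c_2>0$.

\begin{theorem}\label{t:thermal}
In the setting of Theorem \ref{t:global}, there are Maxwellians $M^\infty_y$, with parameters in a compact set depending only on $C_0$, such that
\[
\Big(\int_{\R^3}\Big|\frac{f(\tau,y,w)}{\rho(y)}-M_y^\infty(w)\Big|^2e^{b_0|w|^2}\dd w\Big)^{1/2}\leq C\tau^{-7/8}
\qquad\text{whenever }\tau\geq C\tin\text{ and }\rho(y)\geq\tau^{-19/20}.
\]
If $\rho$ is integrable, then $f(\tau)\to\rho M^\infty$ in $L^1(\dd w\dd y)$.

As $\sup\rho/\tin\to0$, the difference between the moments of $M_y^\infty$ against $(1,w,|w|^2)$ and those of $\lim_{\tau\to\infty}f^\flat(\tau,y,\cdot)/\rho(y)$ tends to zero, uniformly in $y$.
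\end{theorem}

In physical variables, the density on each ray decays like $\tau^{-3}$ and the temperature like $\tau^{-2}$. If the limiting profile of $f^\flat$ is not Maxwellian, then $f$ moves away from $f^\flat$ by a relative amount that does not vanish with the amplitude.

\subsection{Comparison with the classical Landau equation}

For the classical equation with potential exponent $\gamma>-2$, vacuum is stable and collisions are perturbative, by the work of Luk \cite{Luk} and Chaturvedi \cite{Ch}. Equation \eqref{e.main} corresponds to the Coulomb case $\gamma=-3$, where this mechanism fails. In that case, Chaturvedi and Luk \cite{CL} proved linear stability of traveling Maxwellians, and found that the microscopic part decays while the macroscopic part does not.

The closest earlier result is due to Li \cite{Li}. It gives global existence and thermalization along rays for the classical equation with $\gamma\in[-3,-2]$, for small data that are analytic in velocity, of Gaussian type in space, and have a positive velocity marginal. The picture of a homogeneous Landau flow running on each ray at its own rate appears there. Analyticity is used in \cite{Li} to compensate for a loss of derivatives. The argument below avoids this loss, and the smallness threshold depends on finitely many derivatives of the data.

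\subsection{Related work}

The homogeneous relativistic equation was studied by Strain and Taskovi\'c \cite{ST}, whose formulas for the kernel we use, and by Strain and Wang \cite{SW}. Solutions near local equilibria, on the time scale of the Euler equations, were constructed in \cite{OWX}. For large inhomogeneous data, Golding and Henderson \cite{GH} proved global regularity for the classical Landau--Fermi--Dirac equation, where the exclusion principle supplies an $L^\infty$ bound. No such bound is available for \eqref{e.main}.

Hyperboloidal data and Lorentz vector fields are standard in collisionless relativistic kinetic theory \cite{FJS}. Our cold data are a kinetic counterpart of the expanding Euler flows of Grassin \cite{Gr}. Finally, we rely on two theorems for the classical homogeneous equation: global regularity, due to Guillen and Silvestre \cite{GS}, and convergence to equilibrium, due to Carrapatoso, Desvillettes, and He \cite{CDH}.

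\subsection{Difficulties and proof ideas}

In the variables \eqref{e.coords}, transport has size $\tau^{-2}$, and the collision operator is the relativistic one with speed of light $\tau$. To leading order, each ray therefore follows the \emph{classical} homogeneous equation in the time $s\approx\rho(y)\tau$. Since $\rho$ may tend to zero at infinity, there may be rays far from equilibrium at every time.

\subsubsection{The energy}
The linearized operator is dissipative in $L^2(M^{-1})$, where $M$ is the local Maxwellian. Our solutions do not lie in this space, and transporting the weight produces cubic growth in $w$. The norms of \cite{CM} allow larger tails, but they are nonlocal in $w$, so transport costs a derivative. Both obstacles are pointed out in \cite{Li}.

We use the weight $1/(M+\theta)$. Here $\theta$ has a wide Gaussian tail, is a supersolution for large $w$, and tends to zero on bounded sets as $s\to\infty$. This weight is local, and it symmetrizes the linearized operator up to errors that are integrable in time. It is in the spirit of Caflisch's decomposition \cite{Caf}, but it needs no splitting of the unknown. As in \cite{HST}, a slowly decreasing Gaussian exponent absorbs errors that grow in $w$.

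\subsubsection{Higher derivatives}
Derivatives of the local Maxwellian do not decay, so the differentiated equation has source terms that do not decay. We let the norm of order $j$ grow roughly like $\tau^{2(j-1)/3}$. The conservation laws show that each derivative costs only $\tau^{1/2}$, while transport can tolerate any cost below $\tau$. All orders except the highest are estimated one ray at a time.

\subsection{Open problems}

We do not resolve the general large-data problem, and Theorem \ref{t:global} is not a stability theorem for arbitrary small data. Assumptions \eqref{e.upper} and \eqref{e.lower} keep the profiles on different rays in a compact family. This fails without the lower bound. It also fails for typical data on $\{t=0\}$, whose profiles on fast rays are stretched by the Lorentz factor. Extending our method to these cases would require much better stability bounds for the homogeneous flow than Gr\"onwall's inequality gives.

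\subsection{Notation}

We write $\ww=\sqrt{1+|w|^2}$, $\|h\|_{L^q_k}=\|\ww^kh\|_{L^q(\R^3)}$, and similarly $H^j_k$. A star denotes evaluation at $w_*$, and $z=w-w_*$. Gradients, and integrals without a measure, are in $w$. Throughout, $\eta=1/20$. The symbols $\lesssim$ and $\approx$ denote inequalities up to constants that are independent of $\tau$, $y$, and $\sup\rho$.

\subsection{Outline of the paper}

Section \ref{s:prelim} rewrites the equation and recalls known results. Section \ref{s:Q} estimates the collision operator, and Section \ref{s:local} proves short-time existence. Section \ref{s:relax} treats the homogeneous flow and the weight $M+\theta$. The main theorems are proved in Section \ref{s:proof}.

\section{Preliminaries and known results}\label{s:prelim}

\subsection{Form of the equation}

The matrix $S/\sinh^2r$ is the spatial block of the Minkowski projection onto the plane orthogonal to $(p^0,p)$ and $(q^0,q)$. Hence $p^0\QRL$ commutes with Lorentz transformations. Next, applying the vector field $w^0\partial_\tau+\tau^{-2}\sum_{i\leq3}w_iE_i$ to \eqref{e.coords} sends $(t,x)$ to $(p^0,p)$, and sends $(p^0,p)$ to $0$. So this field equals $p^0\partial_t+p\cdot\nabla_x$, and \eqref{e.main} becomes
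\begin{equation}\label{e.milne}
\partial_\tau f+V\cdot Ef=Q_\tau(f,f),\qquad V=\frac w{\tau^2w^0},\qquad V\cdot E=\sum_{i\leq3}V_iE_i .
\end{equation}
Here $Q_\tau$ is defined as in \eqref{e.main}, in the variable $w$, with kernel $\Phi_\tau(w,w_*)=\tau^{-1}\Phi(w/\tau,w_*/\tau)$. We usually write $Q=Q_\tau$, and we set
\[
Q^{\rm s}(f,g)=Q(f,g)+Q(g,f).
\]
The conservation laws say that $\int Q^{\rm s}(f,g)\psi=0$ for $\psi\in{\rm span}\{1,w,w^0\}$.

We solve \eqref{e.milne} on $\LL\times\R^3$. By uniqueness, the invariance of the data under $(y,w)\mapsto(yO^{-1},Ow)$, $O\in SO(3)$, is preserved. The solution therefore defines a function of $(t,x,p)$.

Rescaling the formulas in \cite[Section 2.1]{ST} and \cite[Section 2.1]{HSTT} gives
\begin{equation}\label{e.forms}
Q(f,g)=\nabla\cdot\big(A[f]\nabla g+\beta[f]g\big)=\tr(A[f]D^2g)+\mathsf b[f]\cdot\nabla g+\mathsf c[f]g .
\end{equation}
With $\lambda=\cosh^2r/\big(w^0w_*^0(\tau\sinh r)^3\big)$ and $\beta=2\lambda(w\cosh r-w_*)$, the coefficients are
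\begin{gather*}
A[f]=\int\Phi_\tau f_*\dd w_*,\qquad \beta[f]=\int\beta f_*\dd w_*,\\
\mathsf b[f]=2\int\lambda(\cosh r-1)(w+w_*)f_*\dd w_*,\qquad
\mathsf c[f]=\frac4{\tau^3}\int\frac{\coth r}{w^0w_*^0}f_*\dd w_*+\kappa f,
\end{gather*}
where $0\leq\kappa\lesssim1$. The value $\tau=\infty$ refers to the classical operator, for which $w^0=1$, $\Phi_\infty=|z|^{-3}(|z|^2\Id-z\otimes z)$, $\mathsf b=0$, and $\mathsf c[f]=8\pi f$.

\subsection{Commuting vector fields}

Let $B_i=w^0\partial_{w_i}$. For a word $I$, let $D^I$ be the corresponding product of the fields $E_1,\dots,E_6,B_1,B_2,B_3$.

\begin{lemma}\label{l:commute}
If $(\partial_\tau+V\cdot E)g=Q(f,g)$, then
\[
(\partial_\tau+V\cdot E)D^Ig=\sum_{I'\sqcup I''=I}Q(D^{I'}f,D^{I''}g)+\sum_{|I'|+|I''|<|I|}\mathfrak m\,Q(D^{I'}f,D^{I''}g)+\sum_{1\leq|J|\leq|I|}\mathfrak r\,D^Jg .
\]
The first sum runs over the splittings of $I$ into complementary subwords. The coefficients $\mathfrak m,\mathfrak r$ depend on the words and on $(\tau,w)$, and they satisfy $|\mathfrak m|+|\nabla\mathfrak m|\lesssim\tau^{-1}$ and $|\mathfrak r|\lesssim\min(\tau^{-1},\tau^{-2}\ww)$.
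\end{lemma}

\begin{proof}
The fields $E_a$ obey the Leibniz rule on $Q$, and $[E_a,E_i]$ is a constant combination of these fields. Since $B_i$ generates boosts in momentum, it obeys the Leibniz rule on $w^0Q$. Therefore,
\[
B_iQ(f,g)=Q(B_if,g)+Q(f,B_ig)-V_iQ(f,g).
\]
We also have $[\partial_\tau,B_i]=-\tau|V|^2B_i$, $B_jV_i=\tau^{-2}\delta_{ij}-V_iV_j$, and $|V|\leq\min(\tau^{-1},\tau^{-2}|w|)$. The lemma follows by induction on $|I|$.
\end{proof}

\subsection{Free transport}

Let $e_1,e_2,e_3$ be the generators of boosts, and let $\Upsilon=\int_{\tin}^\tau V\dd\tau'$. Since $V$ is always parallel to $w$,
\[
f^\flat(\tau,y,w)=\fin\big(y\exp(-\Upsilon\cdot e),w\big).
\]
We have $e^{|\Upsilon|}\leq1+2|w|$, and the $w$-derivatives of $\Upsilon$ are bounded. Differentiating this formula, and comparing $\rho$ at the two points, therefore costs only powers of $\ww$. It follows that $f^\flat$ satisfies \eqref{e.upper} and \eqref{e.lower}, uniformly in $\tau$, with a constant $C_1\geq 2C_0$ that depends only on $C_0$. In particular, each $f^\flat(\tau,y,\cdot)/\rho(y)$ belongs to
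\[
\cK=\Big\{G_0\geq0\text{ smooth}:\ \int G_0\geq C_1^{-1},\quad|\partial^\sigma G_0|\leq C_1e^{-|w|^2/C_1}\text{ for }|\sigma|\leq2\Big\}.
\]

Let $M_U$ be the Maxwellian with moments $\int(1,w,|w|^2)M_U=U$. Elements of $\cK$ have mass and temperature bounded above and below. We fix a compact set $\cU$ of moments of Maxwellians whose interior contains the closure of the set of moments of $\cK$.

\subsection{The classical collision operator}

We use the following results on the homogeneous equation $\partial_sG=Q_\infty(G,G)$.

\begin{proposition}\label{p:known}
Let $G_0\in\cK$, and let $M_0$ be the Maxwellian with the same moments.
\begin{enumerate}
\item[(a)] {\rm\cite[Theorems 1.1 and 1.2, Lemma 2.6]{GS}} There is a unique global classical solution $G$ with data $G_0$. Its Fisher information $\int|\nabla G|^2/G$ is nonincreasing, and is bounded by $C\|G_0\|_{H^2_2}$.
\item[(b)] {\rm\cite[Theorem 2 and the moment estimates]{CDH}} For every $k$, $\|G(s)\|_{L^1_k}\leq C_k(1+s)$. Moreover, $\int G\log(G/M_0)\leq C(1+s)^{-4}$.
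\item[(c)] {\rm\cite{Sil}, \cite[Theorem 2.2]{GS}} If $\sup_s\|G(s)\|_{L^2_k}\leq C'$ for a sufficiently large $k$, then $\|G(s)\|_{L^\infty}\leq C''(1+s^{-3/4})$, where $C''$ depends on $C'$.
\end{enumerate}
All constants are uniform over $\cK$.
\end{proposition}

Next, for $\tau\in[1,\infty]$, define a symmetric matrix $\bar A$ and a weight $\nu$ by
\[
\bar A\xi\cdot\xi=\frac{w^0}{\ww^3}\big(|w\times\xi|^2+(w^0)^2|\xi|^2\big),\qquad\nu=\frac{(w^0)^3}{\ww}.
\]
Since $1\leq w^0\leq\ww$, we have
\begin{equation}\label{e.Anu}
\ww^{-3}\Id\leq\bar A\leq\frac{2w^0}{\ww}\Id,\qquad \ww^{-1}\leq\nu\lesssim\ww^{-1}+\tau^{-3}\ww^2 .
\end{equation}
For a Maxwellian $M$, let $Ph$ be the element of $M\,{\rm span}\{1,w,|w|^2\}$ with the same five moments as $h$. The coercivity estimate for the linearized operator \cite{DL}, \cite[Lemma 5 and Corollary 1]{Guo} states that, if $M\psi=P(Mu)$, then
\begin{equation}\label{e.guo}
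-\int u\,Q^{\rm s}_\infty(M,Mu)\gtrsim\int M\big(\bar A_\infty\nabla(u-\psi)\cdot\nabla(u-\psi)+\nu_\infty(u-\psi)^2\big).
\end{equation}
By translation and dilation, this holds uniformly for $M=M_U$ with $U\in\cU$.

\section{Estimates for the collision operator}\label{s:Q}

All estimates in this section are uniform in $\tau\in[1,\infty]$. We fix $m=n+5$, where $n$ is the absolute exponent in the next lemma. We say that $\phi(w)$ satisfies $({\rm H}_R)$ if
\[
\phi\geq0,\qquad\int\phi\geq R^{-1},\qquad\|\phi\|_{L^2_m}\leq R .
\]

\begin{lemma}\label{l:kernel}
There is $n\geq2$ such that the following hold.
\begin{enumerate}
\item[(a)] $0\leq\Phi_\tau\lesssim\ws^n(1+|z|^{-1})\bar A(w)$.
\item[(b)] $|\beta\cdot\xi|\lesssim\ws^n\big[\nu^{1/2}(\bar A\xi\cdot\xi)^{1/2}+1_{|z|\leq1}|z|^{-2}|\xi|\big]$.
\item[(c)] $|\Phi_\tau-\Phi_\infty|\lesssim\tau^{-2}\ww^n\ws^n|z|^{-1}$.
\item[(d)] $|\mathsf b[f]|+|\mathsf c[f]-\kappa f|\lesssim\tau^{-2}\|f\|_{L^2_m}$.
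\item[(e)] If $\phi$ satisfies $({\rm H}_R)$, then $A[\phi]\approx\bar A$, with constants depending on $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=w_*^0w-w^0w_*$ and $v_*=w_*/(\tau w_*^0)$. Expanding the squares, as in \cite{ST}, gives
\begin{equation}\label{e.Z}
\Phi_\tau\xi\cdot\xi=\lambda\big(|Z\times\xi|^2-((Z\times\xi)\cdot v_*)^2\big),\qquad\tau^2\sinh^2r=|Z|^2-|Z\times v_*|^2 .
\end{equation}
We have $1-|v_*|^2=(w_*^0)^{-2}$ and $w^0/(2w_*^0)\leq\cosh r\leq2w^0w_*^0$. Since $Z=w_*^0z-(w^0-w_*^0)w_*$ and $|w^0-w_*^0|\leq|z|/\tau$, we also have $|z|/(2w_*^0)\leq|Z|\leq2w_*^0|z|$. Therefore, up to factors that are powers of $\ws$,
\begin{equation}\label{e.twosided}
\tau\sinh r\simeq|Z|\simeq|z|,\qquad\lambda\simeq\frac{w^0}{|z|^3},\qquad\Phi_\tau\xi\cdot\xi\simeq\frac{w^0|Z\times\xi|^2}{|z|^3}.
\end{equation}

If $|z|\geq1$, then $|z|^{-1}\lesssim\ws/\ww$. Part (a) follows from $|Z\times\xi|\leq\ws(|w\times\xi|+w^0|\xi|)$. Part (b) follows from $|\beta|\lesssim\ws^n(w^0)^2\ww^{-2}$ and $\bar A\geq(w^0/\ww)^3\Id$. If $|z|\leq1$, then $\ww\approx\ws$, so (a) follows from \eqref{e.twosided} and \eqref{e.Anu}. In this case (b) follows from
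\[
|w\cosh r-w_*|\leq|z|+(\cosh r-1)|w|\lesssim\ws|z|,
\]
where we used $\cosh r-1\leq|z|^2/(2\tau^2)$.

Let $d=(\ww^2+\ws^2)/\tau^2$. When $d$ is bounded below, (c) follows from (a). When $d$ is small, the quantities $w^0,w_*^0,\cosh r$ are $1+O(d)$, while $|v_*|^2\leq d$ and $Z=z+O(d|z|)$. Then (c) follows from \eqref{e.Z}.

Part (d) follows from $|w+w_*|\leq|z|+2|w_*|$ and
\[
\lambda(\cosh r-1)\leq\frac{\coth r}{\tau^3w^0w_*^0}\lesssim\frac{\ws^2}{\tau^2|z|}.
\]

The upper bound in (e) follows from (a). For the lower bound, choose $L=L(R)$ with $\int_{B_L}\phi\geq1/(2R)$. For $w_*\in B_L$, \eqref{e.twosided} gives
\[
\Phi_\tau\xi\cdot\xi\gtrsim w^0\ww^{-3}|X|^2,\qquad X=w\times\xi-w^0\frac{w_*}{w_*^0}\times\xi .
\]
The map $w_*\mapsto w_*/w_*^0$ is bi-Lipschitz on $B_L$, uniformly in $\tau$. The set where $|X|\leq\ell w^0|\xi|$ is mapped into a tube of radius $\ell$, so it has measure $O(\ell^2)$. For small $\ell=\ell(R)$, it carries $\phi$-mass at most $1/(4R)$. On the rest of $B_L$, we have $w^0|\xi|\lesssim|X|$, and hence also $|w\times\xi|\lesssim|X|$. This proves (e).
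\end{proof}

We call a weight $F(w)>0$ \emph{admissible} if it is bounded by a Gaussian and $|\nabla\log F|+|w\times\nabla\log F|\lesssim\ww$. The second condition implies $\bar A\nabla\log F\cdot\nabla\log F\lesssim\nu$. For such $F$, define
\[
\|h\|^2=\int\frac{h^2}F,\qquad\|h\|_\nu^2=\int\frac{\nu h^2}F,\qquad\|h\|_*^2=\int\frac{\bar A\nabla h\cdot\nabla h+\nu h^2}F,\qquad[u]^2=\int F\bar A\nabla u\cdot\nabla u .
\]
If $h=Fu$, then
\[
\|h\|_*^2\approx[u]^2+\|h\|_\nu^2,\qquad\|h\|_{L^2_m}\lesssim\min(\|h\|,\|h\|_\nu).
\]
We add a subscript when the weight needs to be specified.

\begin{lemma}\label{l:trilinear}
Let $F$ be admissible, and let $\phi$ satisfy $({\rm H}_R)$. Then
\begin{align}
\Big|\int Q(f_1,f_2)u\Big|&\lesssim\|f_1\|_{L^2_m}\|f_2\|_*[u],\label{e.tri}\\
2\int Q(\phi,h)\frac hF&\leq-c\|h\|_*^2+C\|h\|_\nu^2,\label{e.garding}\\
\Big|\int(Q_\tau-Q_\infty)(f_1,f_2)u\Big|&\lesssim\tau^{-2}\|f_1\|_{H^1_m}\int\ww^n(|f_2|+|\nabla f_2|)|\nabla u| ,\label{e.compare}
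\end{align}
where $c,C$ depend on $R$. For any smooth weight $F>0$,
\begin{equation}\label{e.identity}
2\int Q(\phi,Fu)u=-2\int FA[\phi]\nabla u\cdot\nabla u+\int u^2Q(\phi,F).
\end{equation}
\end{lemma}

\begin{proof}
Integrate by parts in the divergence form \eqref{e.forms}. By Lemma \ref{l:kernel}(a), the term containing $A[f_1]$ is bounded by the right side of \eqref{e.tri}. The part of $\beta[f_1]$ coming from $|z|\geq1$ contributes at most $C\|f_1\|_{L^2_m}\|f_2\|_\nu[u]$.

The remaining part $\beta'$ satisfies $\|\ww^3\beta'\|_{L^4}\lesssim\|f_1\|_{L^2_m}$, by Young's convolution inequality. Let $\tilde f=\ww^{-3/2}F^{-1/2}f_2$. Then $\|\nabla\tilde f\|_{L^2}\lesssim\|f_2\|_*$, so
\begin{equation}\label{e.GN}
\|\tilde f\|_{L^4}\lesssim\|\tilde f\|_{L^2}^{1/4}\|f_2\|_*^{3/4}\leq\|f_2\|_\nu^{1/4}\|f_2\|_*^{3/4}.
\end{equation}
Hence $\beta'$ contributes at most $C\|f_1\|_{L^2_m}\|f_2\|_\nu^{1/4}\|f_2\|_*^{3/4}[u]$. This proves \eqref{e.tri}.

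For $h=Fu$, we have
\[
\int Q(\phi,h)u=-\int FA[\phi]\nabla u\cdot\nabla u-\int u\nabla u\cdot\big(A[\phi]\nabla F+\beta[\phi]F\big).
\]
One more integration by parts gives \eqref{e.identity}. The bounds above show that the last integral is $O([u]\|h\|_\nu^{1/4}\|h\|_*^{3/4})$, so \eqref{e.garding} follows from Lemma \ref{l:kernel}(e) and Young's inequality. Finally, \eqref{e.compare} follows from Lemma \ref{l:kernel}(c) and the definition of $Q_\tau$.
\end{proof}

\section{Short-time existence}\label{s:local}

Let $0<b_0\leq1/(4C_1)$. Its value will be fixed in Section \ref{s:relax}. Define
\[
b(\tau)=b_0(1+\tau^{-\eta}),\qquad\varkappa(\tau)=-b'(\tau)=b_0\eta\,\tau^{-1-\eta},\qquad\omega=e^{-b(\tau)\ww^2}.
\]
Then $\partial_\tau\omega=\varkappa\ww^2\omega$. In this section, all norms use $F=\omega$. For $\tilde h=h/\sqrt\omega$, one has
\[
\|\nabla h\|^2=\int|\nabla\tilde h|^2+(b^2|w|^2+3b)\tilde h^2 .
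\]
Together with \eqref{e.Anu}, this implies
\begin{equation}\label{e.hermite}
\|\ww h\|_\omega+\|h\|_{*,\omega}\lesssim\|Bh\|_\omega .
\end{equation}

For $y_0\in\LL$, let $\chi_{y_0}(y)=(\cosh d)^{-3}$, where $d$ is the hyperbolic distance between $yo$ and $y_0o$. Then $|E\log\chi_{y_0}|\lesssim1$ and $\int\chi_{y_0}\dd y\lesssim1$. Since $\dim\LL=6$, the Sobolev inequality gives
\begin{equation}\label{e.sobolev}
\rho(y_0)^{-2}\|f(y_0)\|_\omega^2\lesssim\sum_{|J|\leq4}\int\chi_{y_0}\rho^{-2}\|E^Jf\|_\omega^2\dd y .
\end{equation}
Define
\[
\cE_k(f)(\tau)=\sup_{y_0}\sum_{|I|\leq k}\int\chi_{y_0}\rho^{-2}\|D^If\|_\omega^2\dd y .
\]
A solution of \eqref{e.milne} is \emph{regular} if it is nonnegative and every $\cE_k$ is locally bounded in $\tau$. By the equation, regular solutions are smooth. We write $\bar\rho=\sup\rho$.

\begin{proposition}\label{p:local}
For every $R$ there is $\eps_R>0$ such that the following hold when $\bar\rho\leq\eps_R\tau_1$.
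\begin{enumerate}
\item[(a)] Let $f_1$ be data at $\tau=\tau_1$ with all $\cE_k(f_1)$ finite, such that $f_1/\rho$ satisfies $({\rm H}_{R/2})$ for all $y$. Then there is a regular solution on an interval whose length depends only on $R$ and on an upper bound for $\cE_{48}(f_1)$. On this interval, $f/\rho$ satisfies $({\rm H}_R)$.
\item[(b)] If $f$ is a regular solution and $f/\rho$ satisfies $({\rm H}_R)$, then $f$ is the only regular solution with its data. Moreover, for $k\geq48$,
\begin{equation}\label{e.tame}
\cE_k(\tau)\leq\cE_k(\tau_1)+C_k\int_{\tau_1}^\tau\big(1+\bar\rho\,\cE_{\lfloor k/2\rfloor+5}\big)\cE_k\dd\tau' .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the linear equation $(\partial_\tau+V\cdot E)g=Q(f,g)$, where $f/\rho$ satisfies $({\rm H}_R)$. Apply Lemma \ref{l:commute}, multiply by $\chi_{y_0}\rho^{-2}D^Ig/\omega$, and integrate. Write $h=D^Ig/\rho$.

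The fields $E_a$ preserve Haar measure and $|V|\leq1$. Hence the transport term and the terms with $\mathfrak r$ contribute $O(\cE_k(g))$. By \eqref{e.garding} and \eqref{e.Anu}, the term $Q(f,D^Ig)$ and the time derivative of $\omega$ contribute, for each $y$, at most
\[
-c\rho\|h\|_*^2+C\|h\|^2+(C\rho\tau^{-3}-\varkappa)\|\ww h\|^2 .
\]
The last term is negative if $\eps_R$ is small. In every other collision term, $|I''|<|I|$. By \eqref{e.tri} and \eqref{e.hermite}, such a term is bounded by a small multiple of $\rho\|h\|_*^2$ plus
\[
C\rho\,\|D^{I'}f/\rho\|^2\,\|BD^{I''}g/\rho\|^2 .
\]
We estimate the factor with the shorter word by \eqref{e.sobolev}. With $k'=\lfloor k/2\rfloor+5$, this gives
\begin{equation}\label{e.linear}
\cE_k(g)(\tau)\leq\cE_k(g)(\tau_1)+C_k\int_{\tau_1}^\tau\cE_k(g)+\bar\rho\big(\cE_{k'}(f)\cE_k(g)+\cE_{k'}(g)\cE_k(f)\big)\dd\tau' .
\end{equation}
Taking $g=f$ proves \eqref{e.tame}. Given the bound \eqref{e.linear}, the linear equation is solved in the usual way by vanishing viscosity. Applying \eqref{e.garding} to the negative part of $g$ shows that it preserves nonnegativity.

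Now let $f^0=f_1$, and let $f^{l+1}$ solve the linear equation with coefficient $f^l$ and data $f_1$. By \eqref{e.linear}, the bound $\cE_{48}(f^l)\leq2\cE_{48}(f_1)$ passes from $l$ to $l+1$ on a short interval. So does $({\rm H}_R)$, because this bound controls the time derivatives of the mass and of the squared $L^2_m$-norm. For $k>48$, we have $k'<k$, so \eqref{e.linear} is linear in the highest norm. By induction on $k$, every $\cE_k(f^l)$ is bounded on the same interval, uniformly in $l$.

Finally, $d^l=f^{l+1}-f^l$ solves
\[
(\partial_\tau+V\cdot E)d^l=Q(f^l,d^l)+Q(d^{l-1},f^l).
\]
The same argument gives $\cE_0(d^l)(\tau)\lesssim\int_{\tau_1}^\tau\cE_0(d^l)+\cE_0(d^{l-1})$. Hence the iterates converge to a regular solution. The same difference estimate proves uniqueness.
\end{proof}

The next lemma allows us to begin the main argument at a large time.

\begin{lemma}\label{l:early}
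Assume that every element of $\cK$ satisfies $({\rm H}_{R/4})$. Let $\tau_*\geq1$ and $\tau_0=\max(\tin,\tau_*)$. If \eqref{e.small} holds with $\eps$ small, depending on $\tau_*$, then there is a regular solution on $[\tin,\tau_0]$. On this interval, $f/\rho$ satisfies $({\rm H}_{R/2})$, and
\begin{equation}\label{e.start}
\cE_{48}(f)\leq C,\qquad\sup_y\|(f-f^\flat)/\rho\|_\omega\leq\tau_0^{-1},
\end{equation}
with $C$ independent of $\tau_*$.
\end{lemma}

\begin{proof}
If $\tin\geq\tau_*$, there is nothing to prove. Otherwise, $\bar\rho\leq\eps\tau_*$. For as long as $({\rm H}_R)$ holds and $\bar\rho\,\cE_{49}\leq1$, estimate \eqref{e.tame} gives $\cE_{49}(f)\leq C(\tau_*)$. The difference $f-f^\flat$ solves the transport equation with zero data and source $Q(f,f)$. By Lemma \ref{l:commute}, \eqref{e.tri}, \eqref{e.hermite}, and \eqref{e.sobolev}, we obtain $\cE_{48}(f-f^\flat)\leq C(\tau_*)\bar\rho$. For small $\eps$, these bounds give the conclusions and strictly improve the two assumptions. Proposition \ref{p:local} then continues the solution up to $\tau_*$.
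\end{proof}

\section{Relaxation estimates}\label{s:relax}

\subsection{The homogeneous flow}

\begin{lemma}\label{l:hom}
There are $b_1,C>0$, depending only on $C_1$, such that for $G_0\in\cK$, the solution in Proposition \ref{p:known} satisfies
\[
\int|G(s)-M_0|^2e^{b_1|w|^2}\leq C(1+s)^{-1/2},\qquad\int\big(G^2+|\nabla G|^2\big)e^{2b_1|w|^2}\leq Ce^{Cs}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{p:known}(b) and Pinsker's inequality, $\|G-M_0\|_{L^1}\lesssim(1+s)^{-2}$. Interpolating with the linear growth of moments, we see that all moments are bounded uniformly in $s$. The Fisher information controls $\|G\|_{L^3}$, so every $\|G\|_{L^2_k}$ is uniformly bounded as well. Then $\|G\|_{L^\infty}\lesssim1$, by Proposition \ref{p:known}(c) and, for small $s$, the inequality $\frac{\mathrm d}{\mathrm ds}\|G\|_{L^\infty}\leq8\pi\|G\|_{L^\infty}^2$.

Since $A[G]\approx\bar A_\infty$, the function $C_1e^{Cs-|w|^2/C_1}$ is a supersolution of the linear equation for $G$, and so it bounds $G$. If $2b_1\leq1/C_1$, this and the bound on the Fisher information give the second estimate.

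Now take $F=e^{-2b_1|w|^2}$. Since $\tr A[G]\gtrsim\nu_\infty\gtrsim A[G]w\cdot w$, we have
\[
Q_\infty(G,F)\leq(-cb_1\nu_\infty+8\pi G)F
\]
for small $b_1$. Let $\tilde G=\ww^{-3/2}F^{-1/2}G$. By \eqref{e.identity} and \eqref{e.GN},
\[
\frac{\mathrm d}{\mathrm ds}\|G\|^2\leq-c\|G\|_*^2+C\|G\|_{L^2_3}\|\tilde G\|_{L^4}^2\leq-\frac c2\|G\|_*^2+C\|\tilde G\|_{L^2}^2\leq C .
\]
In the last step, the part of $\|\tilde G\|_{L^2}^2$ outside a large ball was absorbed by $\|G\|_\nu^2$. Thus $\|G-M_0\|^2\lesssim1+s$, if $b_1$ is small enough that $\|M_0\|\lesssim 1$. We also have $\|G-M_0\|_{L^2}^2\lesssim(1+s)^{-2}$. The Cauchy--Schwarz inequality now gives the first estimate.
\end{proof}

We fix $R$ so that $({\rm H}_{R/4})$ holds for every such $G(s)$, and for every $M_U$ with $U\in\cU$.

\subsection{A weight adapted to the local Maxwellian}

Fix $y$, and let $\delta\in(0,1]$ and $s_*\geq1$ be parameters. For $\tau\geq\tau_0$, define
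\[
s=\rho(y)(\tau-\tau_0),\qquad\tilde s=(s-s_*)_+,\qquad\theta=\delta\,\omega\Big(1+\frac{\tilde s}{\ww^2}\Big)^{-4},\qquad F=M+\theta,
\]
where $M=M_{U(\tau)}$ and $U(\tau)\in\cU$. We require $b_0$ to be so small that $2b_0\leq b_1$ and $M\lesssim\omega^2$. The weight $F$ is admissible, uniformly in all parameters. Unmarked norms use this weight from now on.

Let $\zeta=\sqrt\delta(1+\tilde s)^{-2}+\tau^{-3/2}$. Since $1+\tilde s\leq\tau$, we have
\begin{equation}\label{e.theta}
\delta\tau^{-4}\omega\leq F\lesssim\omega,\qquad\theta\leq\zeta^2\ww^8\omega .
\end{equation}
For any fixed $k,\mu>0$, and $\tau_0$ large depending on $k,\mu,\delta$, we also have
\begin{equation}\label{e.log}
\ww^kM\leq\tau^\mu F .
\end{equation}
Indeed, where $\ww^k\geq\tau^\mu$, the left side is at most $\delta\tau^{-4}\omega$.

Write $h^\perp=h-Ph$. Since $F\geq M$,
\begin{equation}\label{e.split}
\|Ph\|_*\lesssim\|h\|_{L^2_m},\qquad\|h\|_*\leq\|h^\perp\|_*+C\|h\| .
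\end{equation}
Finally, define
\begin{gather*}
\cJ_\phi(h)=2\rho\int Q^{\rm s}(\phi,h)\frac hF-\int\frac{h^2}{F^2}\partial_\tau F,\\
\cD(h)=\rho\|h^\perp\|_*^2+\varkappa\|\ww h\|^2,\qquad\Lambda_0=\rho(1+\tilde s)^{-2}+\tau^{-1-\eta/2}.
\end{gather*}
Thus $\cJ_\phi(h)$ is the time derivative of $\|h\|^2$ under the collision operator linearized at $\rho\phi$. Note that $\rho\zeta\lesssim\Lambda_0$. The integral of $\Lambda_0$ over the times at which $s\geq s_*$ is bounded independently of $s_*$.

The next proposition is the key estimate.

\begin{proposition}\label{p:key}
Assume $|\partial_\tau U|\leq\tau^{-3/2}$. If $b_0$ is small, then $\delta$ is small, and then $\tau_0$ is large, the following hold for $h=Fu$, with constants independent of $s_*$:
\begin{align}
-\int u^2\partial_\tau F&\leq-\frac\varkappa2\|\ww h\|^2+\tau^{-1-\eta/2}\|h\|^2+4\rho\int\frac{\theta u^2}{\ww^2},\label{e.dtF}\\
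\cJ_M(h)&\leq-c\,\cD(h)+C\Lambda_0\|h\|^2,\label{e.JM}\\
\Big|\int Q^{\rm s}(f_1,f_2)u\Big|&\lesssim\big(\|f_1\|_{L^2_m}\|f_2\|_*+\|f_2\|_{L^2_m}\|f_1\|_*\big)\big(\|h^\perp\|_*+\zeta\|h\|\big).\label{e.sym}
\end{align}
\end{proposition}

\begin{proof}
We have $\partial_\tau\theta\geq(\varkappa\ww^2-4\rho\ww^{-2})\theta$, and $|\partial_\tau M|\lesssim\tau^{-3/2}\ww^2M$. Writing $\theta=F-M$ in the term with $\varkappa$ and applying \eqref{e.log} with $\mu=\eta/2$, we obtain \eqref{e.dtF}.

To prove \eqref{e.JM}, we decompose
\[
Q^{\rm s}(M,h)=Q^{\rm s}(M,Mu)+Q(M,\theta u)+Q(\theta u,M).
\]

For the first term, let $M\psi=P(Mu)$. The coefficients of $\psi$ are $O(\|h\|_\nu)$. We replace $Q_\tau$ by $Q_\infty$ using \eqref{e.compare}, and apply \eqref{e.guo}. We then replace $\bar A_\infty,\nu_\infty$ by $\bar A,\nu$, which exceed them by a factor of at most $(w^0)^3=1+O(\tau^{-2}\ww^3)$. For some $k$, both errors are bounded by
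\[
C\tau^{-2}\int M\ww^k(|\nabla u|^2+u^2)\lesssim\tau^{-3/2}\|h\|_*^2,
\]
by \eqref{e.log} and \eqref{e.Anu}. Hence
\begin{equation}\label{e.term1}
\int u\,Q^{\rm s}(M,Mu)\leq-c\int M\big(\bar A\nabla(u-\psi)\cdot\nabla(u-\psi)+\nu(u-\psi)^2\big)+C\zeta\|h\|_*^2 .
\end{equation}

For the second term, a direct calculation gives, uniformly in $\tilde s$,
\[
\frac{D^2\theta}\theta=-2b\Id+4b^2w\otimes w+O(\ww^{-2})\Id+O(\ww^{-2})\,w\otimes w .
\]
By Lemma \ref{l:kernel}(e), $\ww^{-1}\lesssim\tr A[M]\lesssim1$ and $A[M]w\cdot w\lesssim\nu$, with constants depending only on $\cU$. We now fix $b_0$ small enough that the term of order $b$ dominates the term of order $b^2$, up to the part $\tau^{-3}\ww^2$ of $\nu$. Using Lemma \ref{l:kernel}(d) and \eqref{e.Anu}, we find, for some radius $L$,
\[
\frac{Q(M,\theta)}\theta+\frac4{\ww^2}\leq-c\nu+C1_{|w|\leq L}+C\tau^{-2}\ww^2 .
\]
On $B_L$, we have $\theta\lesssim\zeta^2F$. So \eqref{e.identity}, with the weight $\theta$, gives
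\begin{equation}\label{e.term2}
2\int u\,Q(M,\theta u)+4\int\frac{\theta u^2}{\ww^2}\leq-c\int\theta\big(\bar A\nabla u\cdot\nabla u+\nu u^2\big)+C\zeta^2\|h\|_*^2+C\tau^{-2}\|\ww h\|^2 .
\end{equation}

For the third term, \eqref{e.theta} gives $\|\theta u\|_{L^2_m}\lesssim\zeta\|h\|_\nu$. By \eqref{e.tri}, this term contributes $O(\zeta\|h\|_*^2)$.

Since $\int\theta\ww^k\lesssim\zeta^2$ for each $k$, the sum of the negative terms in \eqref{e.term1} and \eqref{e.term2} is at most $-c\|F(u-\psi)\|_*^2+C\zeta^2\|h\|_*^2$. Moreover,
\[
h^\perp=F(u-\psi)+\theta\psi-P(\theta u),
\]
and the last two terms have $\|\cdot\|_*$-norm $O(\zeta\|h\|_*)$. Multiplying by $\rho$ and adding \eqref{e.dtF}, we have shown
\[
\cJ_M(h)\leq-c\rho\|h^\perp\|_*^2+C\rho\zeta\|h\|_*^2-\Big(\frac\varkappa2-\frac C{\tau^2}\Big)\|\ww h\|^2+\tau^{-1-\eta/2}\|h\|^2 .
\]
For small $\delta$ and large $\tau_0$, this and \eqref{e.split} imply \eqref{e.JM}.

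Finally, we prove \eqref{e.sym}. Write $Ph=M\psi'$, and let $\psi'_\tau$ be obtained from $\psi'$ by replacing $|w|^2$ with $2\tau^2(w^0-1)$. By the conservation laws, we may replace $u$ with $u-\psi'_\tau$ on the left side of \eqref{e.sym}. We have $F(u-\psi')=h^\perp-\theta\psi'$ and $|\nabla(\psi'-\psi'_\tau)|\lesssim\tau^{-2}|w|^3\|h\|$. Hence $[u-\psi'_\tau]\lesssim\|h^\perp\|_*+\zeta\|h\|$, and \eqref{e.sym} follows from \eqref{e.tri}.
\end{proof}

\section{Proof of global existence and thermalization}\label{s:proof}

The constants $R$, $b_0$, and $\delta$ are now fixed. We will choose a small $\eps_1$, then a large $s_*$, then a large $\tau_*$, and finally the constant $\eps\leq\eps_R$ of Lemma \ref{l:early}. That lemma gives a regular solution up to $\tau_0=\max(\tin,\tau_*)$. No constant below depends on $\tau_0$.

Define
\[
\phi=\frac f\rho,\qquad U=\int(1,w,|w|^2)\phi,\qquad M=M_U,\qquad g=\phi-M,\qquad h_I=\frac{D^If}\rho .
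\]
Note that $g^\perp=g$. We abbreviate $\|h_j\|^2=\sum_{|I|=j}\|h_I\|^2$, and similarly for other quadratic expressions, with $h_0=\phi$. On each ray, let
\[
N_j(\tau,y)^2=\sup_{\tau_0\leq\tau'\leq\tau}\|h_j\|^2+\int_{\tau_0}^\tau\cD(h_j)\dd\tau' .
\]
The permitted growth rates are
\[
\alpha_j=\tfrac23(j-1)+\eta,\qquad\bar\alpha_j=\alpha_j+\tfrac14(j-24)_+ .
\]

\begin{proposition}\label{p:boot}
Suppose that $f$ is a regular solution on $[\tau_0,T]$. Assume that, for all $\tau\in[\tau_0,T]$ and $y,y_0\in\LL$, we have $U\in\cU$ and
\begin{align}
N_j&\leq\tau^{\bar\alpha_j}&&(1\leq j\leq43),\label{e.B1}\\
\int\chi_{y_0}N_j^2\dd y&\leq\tau^{2\alpha_j}&&(1\leq j\leq47),\label{e.B2}\\
\int\chi_{y_0}\|h_{48}\|^2\dd y&\leq\tau^{2\alpha_{48}}.\label{e.B3}
\end{align}
If $\tau_*$ is large, then $U$ stays in a fixed compact subset of the interior of $\cU$, the function $\phi$ satisfies $({\rm H}_{R/2})$, and $N_0\lesssim1$. Moreover, \eqref{e.B1}--\eqref{e.B3} hold with their right sides halved.
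\end{proposition}

\begin{proof}
We divide the argument into five steps.

\medskip\noindent
{\bf Step one: the moments.}
By \eqref{e.hermite}, \eqref{e.theta}, and \eqref{e.B1}, we have $\|\phi\|_\omega+\|\phi\|_{*,\omega}\lesssim\|h_1\|\leq\tau^\eta$. Collisions conserve $\int(1,w)\phi$. Also, by \eqref{e.tri} with the weight $\omega$,
\[
\Big|\int|w|^2Q(\phi,\phi)\Big|=\Big|\int\big(|w|^2-2\tau^2(w^0-1)\big)Q(\phi,\phi)\Big|\lesssim\tau^{-2+2\eta}.
\]
Since $|V|\leq\tau^{-2}|w|$, we conclude that
\begin{equation}\label{e.U}
|\partial_\tau U|\lesssim\tau^{-2+2\eta},\qquad|EU|\lesssim\tau^\eta .
\end{equation}
With \eqref{e.start}, this shows that $U$ stays within $O(\tau_0^{-9/10})$ of the moments of $f^\flat(\tau_0,y,\cdot)/\rho\in\cK$. This proves the claim about $U$, and it shows that Proposition \ref{p:key} applies.

\medskip\noindent
{\bf Step two: the distance to the local Maxwellian.}
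Fix $y$. We repeatedly use the inequality
\begin{equation}\label{e.forcing}
\int\tau^{-2}\ww\frac{|h'||h|}F\leq\mu\varkappa\|\ww h\|^2+C_\mu\tau^{-3+\eta}\|h'\|^2,\qquad\mu>0,
\end{equation}
which holds for any weight.

First consider the times at which $s\leq s_*$. Let $G(s)$ be the classical homogeneous solution with data $f^\flat(\tau_0,y,\cdot)/\rho$. Then $d=\phi-G(s)$ solves
\[
\partial_\tau d=\rho\big[Q(\phi,d)+Q(d,G)+(Q_\tau-Q_\infty)(G,G)\big]-\rho^{-1}V\cdot Ef .
\]
As long as $\phi$ satisfies $({\rm H}_R)$, Lemmas \ref{l:trilinear} and \ref{l:hom}, together with \eqref{e.Anu} and \eqref{e.forcing}, give
\[
\partial_\tau\|d\|_\omega^2+c\rho\|d\|_{*,\omega}^2+c\varkappa\|\ww d\|_\omega^2\leq C(s_*)\big(\rho\|d\|_\omega^2+\tau^{-3+3\eta}\big).
\]
Since $\int\rho\dd\tau\leq s_*$ over this range, \eqref{e.start} implies $\|d\|_\omega\leq C(s_*)\tau_0^{-3/4}$. For large $\tau_*$, it follows by continuity that $({\rm H}_{R/2})$ holds throughout. In this range, $\delta\omega\leq F\lesssim\omega$. So $\sup\|g\|^2+\int\cD(g)\leq C(s_*)$, and Lemma \ref{l:hom} and step one give
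\begin{equation}\label{e.entry}
\|g\|\leq C(1+s_*)^{-1/4}+C(s_*)\tau_0^{-3/4}\qquad\text{when }s=s_* .
\end{equation}

For $s\geq s_*$, we use
\[
\partial_\tau g=\rho\big[Q^{\rm s}(M,g)+Q(g,g)+Q(M,M)\big]-\rho^{-1}V\cdot Ef-\partial_\tau M .
\]
We bound the linear term by \eqref{e.JM}. The quadratic term contributes $O(\rho\|g\|\|g\|_*^2)$, by \eqref{e.tri}. Since $Q_\infty(M,M)=0$, the next term contributes $O(\rho\tau^{-2}\|g\|_*)$, by \eqref{e.compare}. For the last two terms, we use \eqref{e.forcing} and \eqref{e.U}. As long as $\|g\|\leq\eps_1$, with $\eps_1$ small, we obtain
\begin{equation}\label{e.g}
\partial_\tau\|g\|^2+c\,\cD(g)\leq C\Lambda_0\|g\|^2+C\tau^{-11/4}.
\end{equation}
Here $c$ and $C$ are independent of $s_*$, and so is the bound for $\int\Lambda_0$ over this range. By \eqref{e.entry} and Gr\"onwall's inequality, we can choose $s_*$ and then $\tau_*$ so that $\|g\|\leq\eps_1/2$ whenever $s\geq s_*$. For small $\eps_1$, this gives $({\rm H}_{R/2})$. Combining the two ranges,
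\begin{equation}\label{e.N0}
N_0\lesssim1,\qquad\int_{\tau_0}^T\rho\|g\|_*^2\dd\tau\lesssim1 .
\end{equation}

\medskip\noindent
{\bf Step three: linearization at the solution.}
Let $\Lambda=\Lambda_0+\rho\|g\|_*^2$. By \eqref{e.N0}, $\int_{\tau_0}^T\Lambda\dd\tau\lesssim1$ on every ray. We claim that, for all $h$,
\begin{equation}\label{e.Jphi}
\cJ_\phi(h)\leq-c\,\cD(h)+C\Lambda\|h\|^2 .
\end{equation}

If $s\leq s_*$, then $\rho\leq\Lambda_0$. In this case the claim follows from \eqref{e.dtF}, from \eqref{e.garding} and \eqref{e.Anu}, and from
\[
\Big|\int Q(h,\phi)\frac hF\Big|\lesssim\|h\|(1+\|g\|_*)\|h\|_* .
\]
If $s\geq s_*$, then $\|g\|\leq\eps_1$. By \eqref{e.sym} and \eqref{e.split},
\[
|\cJ_\phi(h)-\cJ_M(h)|\lesssim\rho\big(\eps_1\|h^\perp\|_*+\|g\|_*\|h\|\big)\big(\|h^\perp\|_*+\zeta\|h\|\big).
\]
The implied constant does not depend on $s_*$. For small $\eps_1$, the claim follows from \eqref{e.JM}.

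\medskip\noindent
{\bf Step four: derivatives along a ray.}
Let $1\leq j\leq48$. Apply Lemma \ref{l:commute} with $|I|=j$, and test with $h_I/F$. The splittings in which one subword is empty give $\cJ_\phi(h_I)$, which is bounded by \eqref{e.Jphi}. The other splittings occur in symmetric pairs, so \eqref{e.sym} applies to them. The terms with $\mathfrak r$ are bounded by \eqref{e.forcing}.

For a term with $\mathfrak m$, let $X=\|h_{I'}\|\|h_{I''}\|_*$. Since $[\mathfrak mh_I/F]\lesssim\tau^{-1}\|h_I\|_*$, estimates \eqref{e.tri} and \eqref{e.split} bound this term by
\[
C\rho\tau^{-1}X\big(\|h_I^\perp\|_*+\|h_I\|\big)\leq\mu\rho\|h_I^\perp\|_*^2+\tau^{-1-\eta}\|h_I\|^2+C_\mu\rho\tau^{-1+\eta}X^2 .
\]
Summing over $I$, we obtain
\begin{equation}\label{e.energy}
\partial_\tau\|h_j\|^2+c\,\cD(h_j)\leq C_2\Lambda\|h_j\|^2+C\mathcal S_j-\sum_{|I|=j}\int\frac{V\cdot E\,(D^If)^2}{\rho^2F},
\end{equation}
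where
\[
\mathcal S_j=\rho\sum_{\substack{k+l=j\\k,l\geq1}}\|h_k\|^2\|h_l\|_*^2+\rho\tau^{-1+\eta}\sum_{k+l<j}\|h_k\|^2\|h_l\|_*^2+\tau^{-3+\eta}\sum_{1\leq k\leq j}\|h_k\|^2 .
\]
By \eqref{e.split}, $\int_{\tau_0}^\tau\rho\|h_l\|_*^2\lesssim\tau N_l^2$. In the same way, $\int_{\tau_0}^\tau\rho(\tau')^{-1+\eta}\|h_l\|_*^2\lesssim\tau^\eta N_l^2$.

For $j\leq47$, we bound the transport term in \eqref{e.energy} by \eqref{e.forcing}, with $h'=h_{j+1}$. Gr\"onwall's inequality then gives
\begin{equation}\label{e.ray}
N_j^2\lesssim\|h_j(\tau_0)\|^2+\tau\sum_{\substack{k+l=j\\k,l\geq1}}N_k^2N_l^2+\tau^\eta\sum_{k+l<j}N_k^2N_l^2+\int_{\tau_0}^\tau(\tau')^{-3+\eta}\sum_{1\leq k\leq j+1}\|h_k\|^2\dd\tau' .
\end{equation}
In each product, the smaller index is at most $24$, and $\bar\alpha_k=\alpha_k$ for such indices.

Let $j\leq43$. By \eqref{e.start} and \eqref{e.sobolev}, the first term in \eqref{e.ray} is $O(1)$. By \eqref{e.B1}, the second is $O(\tau^{2\bar\alpha_j-7/30})$, because $1-\frac43+2\eta=-\frac7{30}$. By \eqref{e.B1} and \eqref{e.N0}, the third is $O(\tau^{2\bar\alpha_j-\eta})$.

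When $j=43$, the fourth term requires a pointwise bound for $h_{44}$. By \eqref{e.theta}, \eqref{e.sobolev}, \eqref{e.B2}, and \eqref{e.B3},
\[
\|h_{44}\|\lesssim\tau^{2+\alpha_{48}}\leq\tau^{\bar\alpha_{44}} .
\]
Since $\bar\alpha_{j+1}-\bar\alpha_j\leq\frac{11}{12}$, the fourth term is therefore bounded by
\[
C\tau^{2\bar\alpha_j}\int_{\tau_0}^\infty(\tau')^{-7/6+\eta}\dd\tau'\lesssim\tau_0^{-\eta}\tau^{2\bar\alpha_j}.
\]
Altogether, $N_j^2\lesssim\tau_0^{-\eta}\tau^{2\bar\alpha_j}$. For large $\tau_*$, this improves \eqref{e.B1}.

For $j\leq47$, we integrate \eqref{e.ray} against $\chi_{y_0}$. In each product, we bound the factor with the smaller index pointwise, and the other factor by \eqref{e.B2} or \eqref{e.N0}. The last term is bounded by \eqref{e.B2} and \eqref{e.B3}. The same computation, with $\alpha_j$ in place of $\bar\alpha_j$, gives $\int\chi_{y_0}N_j^2\dd y\lesssim\tau_0^{-\eta}\tau^{2\alpha_j}$. This improves \eqref{e.B2}.

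\medskip\noindent
{\bf Step five: the highest order.}
For $j=48$, the transport term must be integrated by parts. The rate $\Lambda$ depends on $y$, so we put it into the weight. Let
\[
\Theta(\tau,y)=C_2\int_{\tau_0}^\tau\Lambda\dd\tau',
\]
which is bounded. We need estimates for $E\log F$ and $E\Theta$.

Since $|Es|\lesssim s\lesssim1+\tilde s$, we have $|E\log\theta|\lesssim1$ and $|E\int_{\tau_0}^\tau\Lambda_0|\lesssim1$. By \eqref{e.U} and \eqref{e.log}, $|EM|\lesssim\tau^{2\eta}F$. Hence $|E\log F|\lesssim\tau^{2\eta}$. Next, $Eg=\rho^{-1}Ef-\phi E\log\rho-EM$, so
\[
\int_{\tau_0}^\tau\rho\|Eg\|_*^2\lesssim\int_{\tau_0}^\tau\rho\big(\|h_1\|_*^2+\|g\|_*^2+\tau^{2\eta}\big)\lesssim\tau^{1+2\eta}.
\]
The norm $\|\cdot\|_*$ depends on $y$ only through $F$. By \eqref{e.N0} and the Cauchy--Schwarz inequality,
\[
|E\Theta|\lesssim1+\int_{\tau_0}^\tau\rho\big(\tau^{2\eta}\|g\|_*^2+\|g\|_*\|Eg\|_*\big)\lesssim\tau^{1/2+\eta}.
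\]

Multiply \eqref{e.energy} by $\chi_{y_0}e^{-\Theta}$ and integrate in $y$. The term with $\Lambda$ cancels. We have shown that
\[
\big|E\log\big(\chi_{y_0}e^{-\Theta}\rho^{-2}F^{-1}\big)\big|\lesssim\tau^{1/2+\eta}.
\]
After integrating by parts, the transport term is therefore at most
\[
C\tau^{-3/2+\eta}\int\chi_{y_0}e^{-\Theta}\|\ww h_{48}\|^2\dd y .
\]
For large $\tau_*$, this is absorbed by $\cD(h_{48})$, since $\varkappa\approx\tau^{-1-\eta}$. We are left with
\[
\int\chi_{y_0}\|h_{48}(\tau)\|^2\dd y\lesssim1+\int\chi_{y_0}\int_{\tau_0}^\tau\mathcal S_{48}\dd\tau'\dd y .
\]
The products in $\mathcal S_{48}$ involve only indices up to $47$. As in step four, the right side is $O(\tau_0^{-\eta}\tau^{2\alpha_{48}})$. This improves \eqref{e.B3} and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
By \eqref{e.start} and \eqref{e.sobolev}, the assumptions of Proposition \ref{p:boot} hold at $\tau_0$, with room to spare, once $\tau_*$ is large. For a regular solution, the quantities in these assumptions are locally Lipschitz in $\tau$, uniformly in $y$ and $y_0$. This follows from \eqref{e.theta}, \eqref{e.tri}, and \eqref{e.hermite}.

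Let $T^*$ be the supremum of the times up to which a regular solution exists and satisfies these assumptions. Suppose $T^*<\infty$. By Proposition \ref{p:boot}, $\cE_{48}$ is bounded on $[\tau_0,T^*)$, and $({\rm H}_{R/2})$ holds there. Proposition \ref{p:local} then extends the solution past $T^*$. The improved bounds and continuity show that the assumptions also hold past $T^*$, which is a contradiction.

Hence the solution is global. Uniqueness follows from Proposition \ref{p:local}(b). The stated bounds follow from $({\rm H}_R)$, \eqref{e.start}, and \eqref{e.N0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thermal}]
By \eqref{e.U}, $U(\tau,y)$ has a limit $U_\infty(y)\in\cU$, and $|U-U_\infty|\lesssim\tau^{-9/10}$. Set $M_y^\infty=M_{U_\infty(y)}$.

Suppose that $\tau\geq4\tau_0$ and $\rho(y)\geq\tau^{-1+\eta}$. On $[\tau/2,\tau]$, we then have $s\geq\tau^\eta/4\geq s_*$, provided $\tau_*$ is large. So \eqref{e.g} applies on this interval. Moreover,
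\[
\rho\nu+\varkappa\ww^2\geq\rho^{2/3}\varkappa^{1/3}\gtrsim\tau^{-1+\eta/3},
\]
which gives $\cD(g)\gtrsim\tau^{-1+\eta/3}\|g\|^2$. Integrating \eqref{e.g} over $[\tau/2,\tau]$, we obtain
\[
\|g(\tau)\|^2\lesssim e^{-c\tau^{\eta/3}}+\tau^{-7/4}\lesssim\tau^{-7/4}.
\]
Since $F\lesssim e^{-b_0|w|^2}$ and $\tau_0\leq\tau_*\tin$, this proves the first assertion. Every fixed $y$ eventually satisfies $\rho(y)\geq\tau^{-1+\eta}$. The convergence in $L^1$ therefore follows from dominated convergence.

Finally, the moments of $f^\flat/\rho$ vary by $O(\tau_0^{-1})$ on $[\tau_0,\infty)$. By step one above, their limit differs from $U_\infty$ by $O(\tau_0^{-9/10})$. As $\sup\rho/\tin\to0$, we may let $\tau_*\to\infty$, which does not change the solution, by uniqueness. This proves the last assertion.
\end{proof}

\end{document}
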